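\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\TT}{\mathbf{T}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Nonradial $3D$ NLW]{Global existence for nonradial $3D$ NLW down to the scaling exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $3D$ defocusing wave equation with power $\frac{5+\sqrt{17}}{2}\le p<5$ is globally well-posed in $H^s\times H^{s-1}$ for every $s$ above the scaling exponent. No symmetry or smallness is assumed. For the other powers $p>3$ we cover more than six sevenths of the interval between the scaling exponent and the energy regularity. We first derive bilinear estimates from the energy flux through null planes. Next, a Morawetz estimate coupling two different times shows that the solution rarely concentrates. A recursion on the frequency then controls a family of almost conserved energies on long intervals.
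\end{abstract}

\maketitle

\section{Introduction}

This paper deals with real solutions of the defocusing wave equation on $\R^3$
\begin{equation}\label{NLW}
\partial_{tt}u-\Delta u=-F(u),\qquad F(u):=|u|^{p-1}u,\qquad 3<p<5,
\end{equation}
with data $(u_0,u_1)$ in the inhomogeneous space $H^s\times H^{s-1}$. A strong solution on a compact interval is a function $u\in L^{2(p-1)}_{t,x}$, with $(u,\partial_tu)$ continuous in $H^s\times H^{s-1}$, that satisfies the Duhamel formula. The equation is invariant under
\begin{equation}\label{Scaling}
u^\lambda(t,x):=\lambda^{-\frac{2}{p-1}}u\Big(\frac t\lambda,\frac x\lambda\Big),
\end{equation}
and the corresponding critical exponent is $s_c:=\frac32-\frac2{p-1}\in(\frac12,1)$.

We shall use the following local theory (Lindblad and Sogge \cite{LS}). Let $s_c<s<1$. For each $M$ there is $\tau(M)>0$ such that data of norm at most $M$ generate a unique strong solution on $[-\tau,\tau]$, which depends continuously on the data. For $s<s_c$ the problem is ill-posed \cite{CCT}. Regular solutions conserve the energy
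\[
E(u(t)):=\int_{\R^3}\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac{|u|^{p+1}}{p+1}\,dx .
\]
In particular $C_c^\infty$ data give global solutions, compactly supported in $x$, with $(u,\partial_tu)\in C(\R;H^2\times H^1)$ \cite{J}.

It is expected that all solutions are global as soon as $s>s_c$. Using the Fourier truncation method of Bourgain \cite{B}, Kenig, Ponce and Vega \cite{KPV} obtained global solutions for
\begin{equation}\label{KPVrange}
s>s_c+\frac{2}{7-p}(1-s_c).
\end{equation}
The cubic equation was studied further in \cite{GP,BC,R2}. For radial data Dodson \cite{D2,D3} reached the critical space, for $p=3$ and for $3<p<5$. For general data, Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved scattering under the a priori assumption that the critical norm stays bounded. To our knowledge \eqref{KPVrange} is still the best unconditional range for general data when $3<p<5$. It leaves out more than half of the interval $(s_c,1)$.

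We settle the subcritical problem for an interval of powers, and we come close for the others.

\begin{thm}\label{Main}
Let $3<p<5$, $p_0:=\frac{5+\sqrt{17}}2\approx4.56$, and
\[
s(p):=s_c+\frac{\theta}{2p+\theta}(1-s_c),\qquad
\theta:=\begin{cases}\dfrac{3(5p-p^2-2)}{2p+6},&3<p<p_0,\\[2mm] 0,&p_0\le p<5.\end{cases}
\]
Then \eqref{NLW} is globally well-posed in $H^s\times H^{s-1}$ for $s(p)<s<1$, and the norm of the solution grows at most polynomially in time. If $p\ge p_0$, then $s(p)=s_c$ and, for every $\epsilon>0$,
\[
\|(\partial_tu,\nabla u)(t)\|_{H^{s-1}}\le C\big(p,s,\epsilon,\|(u_0,u_1)\|_{H^s\times H^{s-1}}\big)\,(1+|t|)^\epsilon .
\]
\end{thm}

\begin{rem}
For $p\ge p_0$ the range is optimal up to its endpoint. For $p<p_0$ we fall short of $s_c$, by less than $\frac17(1-s_c)$. For instance, if $p=4$ then $s_c\approx0.833$ and $s(4)=\frac{149}{177}\approx0.842$, whereas \eqref{KPVrange} requires $s>0.944$. We prove neither scattering nor the endpoint $s=s_c$.
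\end{rem}

We now fix some notation. We write $\partial:=(\partial_t,\nabla)$ and
\[
\gamma:=2(1-s_c)=\frac{5-p}{p-1},\qquad \nu:=\frac{p+9}{p-3},\qquad\text{so that}\quad \theta=\frac{(\nu-3p+5)_+}{\nu+1}.
\]
Let $0\le\phi\le1$ be a smooth radial function, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Frequencies $k,K,H$ are dyadic. We set $P_{\le K}:=\phi(D/K)$, $P_K:=P_{\le K}-P_{\le K/2}$, $u_{\le K}:=P_{\le K}u$ and $u_K:=P_Ku$. All convolutions act in $x$.

Let $J\subset[0,T]$ be an interval. For $\omega\in S^2$ and $\sigma\in\R$, let $\Pi_{\omega,\sigma}$ be the piece of null plane $\{t\in J,\ x\cdot\omega=t+\sigma\}$. It carries the measure $dt\,dx'$, where $x'$ is the component of $x$ orthogonal to $\omega$. The gradient in $x'$ is $\nabla_{\omega^\perp}$. For a function $w$ on $J\times\R^3$ we define
\[
[w]_K:=\sup\big\{\|w\,e^{-it|D|}f\|_{L^2(J\times\R^3)}:\ \|f\|_{L^2}\le1,\ \operatorname{supp}\hat f\subset\{K/4\le|\xi|\le4K\}\big\}.
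\]
This quantity is subadditive, monotone in $|w|$, and invariant under spatial translations. The next proposition is proved in Section \ref{SecNull}.

\begin{prop}[\textbf{``Null plane estimates''}]\label{PropNull}
\ 
\begin{itemize}
\item[(a)] Let $k,K\ge1/T$. Let $g$ be real, with spatial frequencies in $\{k/2\le|\xi|\le2k\}$. Assume that $\|\partial g\|_{L^\infty_tL^2_x}\le1$ and that, for all $\omega$ and $\sigma$,
\[
\|\nabla_{\omega^\perp}g\|_{L^2(\Pi_{\omega,\sigma})}+\|(\partial_t+\omega\cdot\nabla)g\|_{L^2(\Pi_{\omega,\sigma})}\le1 .
\]
Then $k[g]_K+[\partial g]_K\lesssim\min(k,K)\log(2+T(k+K))$.
\item[(b)] Let $[w_1]_K,[w_2]_K\le1$ and $\|w_1\|_{L^\infty}\|w_2\|_{L^\infty}\le M$. Let $\mathfrak m$ be a symbol bounded by $1$ and supported in $\{K/4\le|\xi|\le4K\}$. Then on every $I=[t_0,t_1]\subset J$
\[
\Big\|w_1\int_{t_0}^te^{-i(t-t')|D|}\mathfrak m(D)(w_2h)(t')\,dt'\Big\|_{L^2(I\times\R^3)}\lesssim\log(2+MT)\|h\|_{L^2(I\times\R^3)} .
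\]
\end{itemize}
\end{prop}

Let us describe the strategy and its sources. The scheme is the one used by Roy \cite{R1} for the radial Klein--Gordon equation, which builds on the $I$-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT1,CKSTT2}. One proves a Morawetz estimate for the mollified solution, with errors of the same kind as the increment of the mollified energy. That estimate bounds the number of intervals on which the solution is really nonlinear, and the two bounds are closed together by a continuity argument.

In \cite{R1} the Morawetz weight is centred at the origin and is exploited through the radial Sobolev inequality. Without symmetry, Kwon and Roy \cite{KR} obtained only tower-type bounds. We need a polynomial bound with a good exponent, and we get it from an interaction estimate.

Such estimates are known to be hard to find for wave equations \cite{T}, and Dodson \cite{D4} used a spatially truncated one in the energy-critical case. Ours pairs the stress-energy tensor at two points of spacetime with different times. Its positivity is a determinant inequality, in the spirit of Serre \cite{Se}. The terms of bad sign contain $u^2$ without derivatives. Because $p<5$, the potential energy absorbs them, up to a remainder that decays with the length $L$ at which the weight is smoothed. We let $L$ be small near the times we wish to count and grow slowly away from them. A slowly varying scale in a Morawetz weight also appears in \cite{D1}.

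Outside these times, a wave of frequency $K$ sees the solution as a small potential. This follows from the flux of energy through null planes and the plane wave decomposition behind Tataru's null frames \cite{Ta}; for free waves the resulting bilinear estimates go back to Klainerman and Machedon \cite{KM}. We obtain a recursion on the frequency. It is related to the long time Strichartz estimates of Dodson \cite{D1}, and to the recursion by which Su and Zhao \cite{SZ} recently treated the $3D$ cubic Schr\"odinger equation for $s>\frac12$. Their nonlinearity is a polynomial. Ours is not, so arbitrarily low frequencies $k$ act directly on $K$, with a weight $(k/K)^p$. The exponent $p_0$ is the point at which this weight compensates the loss in the Morawetz count.

\section{Proof of Theorem \ref{Main}}

Here we deduce the theorem from five propositions, whose proofs come afterwards.

Let $A_0:=\frac{1-s}{s-s_c}$. The condition $s>s(p)$ means $\theta A_0<2p$. Fix $A>A_0$ with $\theta A<2p$, and then $\delta>0$ small in terms of $p,s,A$. Implicit constants may depend on $p,s,A,\delta$. In exponents of the form $C\delta$, the constant $C$ does not depend on $\delta$. Let $N$ be dyadic and large in terms of these parameters. We set
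\[
T:=N^A,\qquad J=[0,T']\subset[0,T],\qquad m_K:=\max(1,K/N)^{1-s}.
\]

Let $u$ be a solution with $C^\infty_c$ data. For $H\ge N$, the function $v=u_{\le H}$ solves
\[
\partial_{tt}v-\Delta v+F(v)=R_H:=F(u_{\le H})-P_{\le H}F(u).
\]
Fix a Schwartz function $\Phi\ge0$ of integral $1$ with $\hat\Phi$ supported in $\{|\xi|\le2^{-10}\}$, and put $\Phi_H:=H^3\Phi(H\cdot)$. Let $\mathcal Dv:=(Hv,\partial v)$ and
\[
\Err_H(J):=\|\Phi_H*(R_H\,\mathcal Du_{\le H})\|_{L^1(J\times\R^3)} .
\]
Since $\frac d{dt}E(v)=\int R_H\partial_tv\,dx$, the variation of $E(u_{\le H})$ on $J$ is at most $\Err_H(J)$. Our bootstrap hypothesis is
\begin{equation}\label{Boot}
\sup_{t\in J}E(u_{\le H}(t))\le2m_H^2\quad\text{and}\quad\Err_H(J)\le m_H^2\qquad\text{for all }H\ge N .
\end{equation}

\begin{prop}[\textbf{``Mollified energies at time $0$''}]\label{PropInit}
Let $s_c<s<1$. If $\|(u_0,u_1)\|_{H^s\times H^{s-1}}\le M$, then $\sum_{H\ge1}H^{-2(1-s)}E(u_{\le H}(0))\le C(M)$.
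\end{prop}

For the Morawetz estimate, let $v:=u_{\le N}$, $a:=(-\partial_tv,\nabla v)$, and
\[
S:=\Phi_N*(a\otimes a),\qquad V:=\tfrac{p-1}{2(p+1)}\,\Phi_N*|v|^{p+1}.
\]
Points of spacetime are written $X=(t,x)$ and $X'=(t',x')$, and a prime on a field means evaluation at $X'$. For symmetric matrices let $\langle\mathsf A,\mathsf B\rangle:=\tr\mathsf A\tr\mathsf B-\tr(\mathsf{AB})$. Then $\langle a\otimes a,a'\otimes a'\rangle=|a\wedge a'|^2$, so
\[
\Gamma(X,X'):=\langle S,S'\rangle+V\tr S'+V'\tr S+VV'\ge0 .
\]

\begin{prop}[\textbf{``Almost Morawetz estimate''}]\label{PropMor}
Assume \eqref{Boot}. Let $1\le L_0\le T$, $0<c_0\le N^{-\delta}$ and $t_1,\dots,t_n\in J$ with $n\ge1$. Put $L(t):=L_0+c_0\min_i|t-t_i|$. Then
\[
\iint_{(J\times\R^3)^2}\frac{\Gamma(X,X')\,dX\,dX'}{\big(L(\frac{t+t'}2)+|X-X'|\big)^{2-\delta}}\lesssim T^\delta\big(1+nc_0+nc_0^{-1}L_0^{-\gamma}\big).
\]
\end{prop}

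We call $t\in J$ an \emph{$\eta$-active} time if $\|u_k(t)\|_{L^\infty}>(\eta k)^{1/2}$ for some $k\le N/2$.

\begin{prop}[\textbf{``Covering of the active times''}]\label{PropCover}
Assume \eqref{Boot}, and let $N^{-1-A\frac{5-p}{p-3}}\le\eta\le N^{-\delta}$. The $\eta$-active times can be covered by $O(N^{C\delta}\eta^{-2})$ intervals of length $O(N^{C\delta}\eta^{-4/\gamma})$.
\end{prop}

The size of the solution at frequency $K$ is measured by
\[
Z_K:=m_K^{-1}\sup\big\{\|w\,\partial u_K\|_{L^2(J\times\R^3)}:\ [w]_K\le1,\ \|w\|_{L^\infty}\le K^{1/2}\big\}.
\]
With $c_1:=\frac12(p-1)(s-s_c)$, we also set
\[
\varepsilon_k:=\begin{cases}k^{-\frac{5-p}2},&k\le1,\\ k^{-c_1},&k\ge1,\end{cases}\qquad Y_K:=\sum_k\min(1,k/K)^{p-\delta}\varepsilon_kZ_k .
\]

\begin{prop}[\textbf{``Long time bounds''}]\label{PropLong}
Assume \eqref{Boot}. Then $Z_K\lesssim1$ and $Y_K\lesssim K^{-\delta}$ for all $K\ge2^{-20}N$.
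\end{prop}

\begin{prop}[\textbf{``Almost conservation law''}]\label{PropAcl}
Assume \eqref{Boot}. Then $\Err_H(J)\lesssim H^{-\delta/2}m_H^2$ for all $H\ge N$.
\end{prop}

The proof of Theorem \ref{Main} has three steps. By time reversal we consider only $t\ge0$. In the first two steps the data are in $C_c^\infty$ and have norm at most $M$.

\begin{itemize}
\item \emph{Control of the mollified energies.} For dyadic $\lambda\ge1$ and $H\ge N$, Proposition \ref{PropInit} gives
\[
E\big((u^\lambda)_{\le H}(0)\big)=\lambda^{-\gamma}E(u_{\le\lambda H}(0))\le C(M)\lambda^{-2(s-s_c)}N^{2(1-s)}m_H^2 .
\]
Choose $\lambda\sim_MN^{A_0}$ so that this is at most $m_H^2$. Given $T_0>0$, choose $N\sim_M(1+T_0)^{1/(A-A_0)}$, large, so that $\lambda T_0\le T$.

We claim that $u^\lambda$ satisfies \eqref{Boot} on $[0,T]$. It belongs to $C([0,T];H^2)$, so $\|R_H\|_{L^2}=O(H^{-1})$ with a constant depending on the solution. Hence the left sides in \eqref{Boot} are bounded uniformly in $H$, and only finitely many $H$ need to be checked. These conditions depend continuously on $T'$ and hold at $T'=0$. Whenever they hold, Proposition \ref{PropAcl} improves them to $\Err_H\le\frac12m_H^2$ and $E\le\frac32m_H^2$. The claim follows.

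\item \emph{Bounds in $H^s\times H^{s-1}$.} We apply Proposition \ref{PropAcl} to $u^\lambda$ and undo the scaling. For $t\le T_0$ and $H\ge\lambda N$ this gives
\[
E(u_{\le H}(t))\le E(u_{\le H}(0))+C(M)(H/\lambda)^{-\delta/2}H^{2(1-s)} .
\]
By Proposition \ref{PropInit}, $\sum_{H\ge\lambda N}H^{-2(1-s)}E(u_{\le H}(t))\le C(M)$. Therefore
\begin{equation}\label{Growth}
\|\partial u(t)\|_{H^{s-1}}\le C(M)(\lambda N)^{1-s}\le C(M)(1+T_0)^{\frac{(1-s)(A_0+1)}{A-A_0}} .
\end{equation}
Integrating $\partial_tu$ in time, we also get a polynomial bound for $\|u(t)\|_{H^s}$.

\item \emph{Global existence.} Approximate the given data by $C_c^\infty$ data. The corresponding solutions are uniformly bounded in $H^s\times H^{s-1}$ on $[0,T_0]$. The local theory can thus be iterated with a fixed time step. It shows that they converge to a strong solution on $[0,T_0]$, which is unique, depends continuously on the data, and satisfies \eqref{Growth}. If $p\ge p_0$, then $\theta=0$ and $A$ is arbitrary, so the exponent in \eqref{Growth} is as small as we like. \qed
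\end{itemize}

\section{Proof of ``Mollified energies at time $0$''}

By Plancherel, $\sum_{H\ge1}H^{-2(1-s)}\|\partial u_{\le H}(0)\|_{L^2}^2\lesssim M^2$. By the Sobolev inequality,
\[
\|P_{\le H}u_0\|_{L^{p+1}}^{p+1}\lesssim M^{p+1}\big(1+H^{\frac{3(p-1)}2-(p+1)s}\big).
\]
The exponent of $H$ equals $2(1-s)-(p-1)(s-s_c)<2(1-s)$, so the potential energies can be summed as well. \qed

\section{Proof of ``Long time bounds''}

This section relies on Proposition \ref{PropCover}, which is proved independently in Section \ref{SecMor}. We write $a\lessapprox b$ for $a\lesssim(\log(N+K_*))^Cb$, where $K_*$ is the largest frequency in the inequality. Since $k^{-\frac{5-p}2}m_k^{p-1}\le k^{-2c_1}$ for $k\ge1$, we have
\begin{equation}\label{Eps}
(\log(2+k))^C\,k^{-\frac{5-p}2}m_k^{p-1}\lesssim\varepsilon_k .
\end{equation}
This will absorb the logarithms in sums over $k$. The letter $\tau$ stands for an arbitrary spatial translation, and $\mu$ for a probability measure on $\R^3$ that may change from line to line.

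\subsection{Bilinear estimates}
Let $H\ge N$ and $v=u_{\le H}$, with energy density $e$. Convolve the identity $\partial_te-\dive(\partial_tv\nabla v)=R_H\partial_tv$ with $\Phi_H$, and integrate it over $\{t\in J,\ x\cdot\omega\ge t+\sigma\}$. By \eqref{Boot},
\[
\int_{\Pi_{\omega,\sigma}}\Phi_H*\big(|\nabla_{\omega^\perp}v|^2+|(\partial_t+\omega\cdot\nabla)v|^2\big)\lesssim m_H^2 .
\]
Given $k$, take $H=\max(N,2k)$, so that $u_k=P_kv$. The kernel of $P_k$ is dominated by $\kappa:=k^3(1+k|x|)^{-4}$, and $\kappa\lesssim\kappa*\Phi_H$ because $k\le H$. Hence $|P_kh|^2\lesssim\kappa*\Phi_H*|h|^2$. It follows that $u_k/m_k$ satisfies the hypotheses of Proposition \ref{PropNull}(a), up to a constant.

Let $W_k:=\sum_{k'\le k}|u_{k'}|$. By Bernstein's inequality,
\begin{equation}\label{Sup}
\|W_k\|_{L^\infty}+k^{-1}\|\partial u_k\|_{L^\infty}\lesssim k^{1/2}m_k .
\end{equation}
For frequencies at most $1/T$ we combine \eqref{Sup} with the trivial bound $[w]_K\le T^{1/2}\|w\|_{L^\infty}$. For the others we use Proposition \ref{PropNull}(a). If $K\ge1/T$ or $k\lesssim K$, we obtain
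\begin{equation}\label{Weights}
[W_k]_K\lessapprox m_{\min(k,K)},\qquad[\partial u_k]_K\lessapprox\min(k,K)\,m_k .
\end{equation}
Now $Ku_K$ is the convolution of $\nabla u_K$ with a kernel of $L^1$ norm $O(1)$. So \eqref{Sup}, \eqref{Weights} and the definition of $Z_K$ give, for $k\lesssim K$,
\begin{equation}\label{Bil}
\big\|\tau\big(W_k+k^{-1}|\partial u_k|\big)\,\big(K|u_K|+|\partial u_K|\big)\big\|_{L^2(J\times\R^3)}\lessapprox m_km_KZ_K .
\end{equation}

Let $\Omega\subset J$ contain no $\eta$-active time. Put $\eta_k:=\eta$ for $k\le N/2$ and $\eta_k:=1$ otherwise. On $\Omega$ we have $W_k+k^{-1}|\nabla u_k|\lesssim(\eta_kk)^{1/2}m_k$. We use this for $p-3$ factors and \eqref{Bil} for the two others, and find
\begin{equation}\label{Rest}
\|W_k^{p-2}u_k\|_{L^2(\Omega\times\R^3)}+k^{1-p}\big\||\nabla u_k|^{p-1}\big\|_{L^2(\Omega\times\R^3)}\lessapprox\eta_k^{\frac{p-3}2}k^{-\frac{5-p}2}m_k^{p-1}Z_k .
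\end{equation}
By \eqref{Sup}, the same bound holds on $\Omega=J$ with all $\eta_k=1$. In that case $\nabla u_k$ may be replaced by $\partial u_k$.

\subsection{The nonlinearity}
Let $d:=\lceil p\rceil-1\le4$. The derivative $F^{(d)}$ is globally H\"older continuous of order $p-d$. Thus $F$ differs from its Taylor polynomial of degree $d$ at $z_0$ by $O(|z-z_0|^p)$.

Let $b:=u_{\le K/32}$, and let $\kappa_K$ be the kernel of $P_K$. This operator annihilates $1,b,\dots,b^4$. Expanding $F(b(x-y))$ around $b(x)$, we get
\begin{equation}\label{Taylor}
|P_KF(b)(x)|\lesssim\int|\kappa_K(y)|\,|b(x-y)-b(x)|^p\,dy\lesssim K^{-p}\,\mu*|\nabla b|^p(x).
\end{equation}
Moreover $|F(u_{\le k})-F(u_{\le k/2})|\lesssim W_k^{p-1}|u_k|$. We telescope, and we apply H\"older's inequality to the dyadic sum that defines $b$. This yields
\begin{equation}\label{Point}
|P_KF(u)|\lesssim\mu*\Big(K^{-p}\sum_{k\le K/32}(K/k)^\delta|\nabla u_k|^p+\sum_{k\ge K/16}W_k^{p-1}|u_k|\Big).
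\end{equation}
The same bound holds for $P_KF(u_{\le H})$ if $H\ge K/32$.

\subsection{The recursion}
Since $\|\partial u_K\|_{L^\infty_tL^2_x}\lesssim m_K$, the definition of $Z_K$ gives
\begin{equation}\label{Triv}
Z_K\lesssim(KT)^{1/2}.
\end{equation}
Let $K\ge1/T$. Suppose that the $\eta$-active times are covered by $n$ intervals of length $\ell$, and let $\Omega$ be the rest of $J$. We also allow $n=0$, $\Omega=J$, $\eta=1$. We claim that
\begin{equation}\label{Rec}
Z_K\lesssim(n+1)^{1/2}+(Kn\ell)^{1/2}+(\log(N+K))^C\sum_k\min(1,k/K)^{p-\delta}\eta_k^{\frac{p-3}2}\varepsilon_kZ_k .
\end{equation}

The covering intervals contribute $(Kn\ell)^{1/2}$, as in \eqref{Triv}. On $\Omega$ we use $U:=(\partial_t-i|D|)u_K$, which solves $(\partial_t+i|D|)U=-P_KF(u)$. The components of $\partial u_K$ are real or imaginary parts of $U$ and of its Riesz transforms. We write the Duhamel formula on each of the at most $n+1$ components of $\Omega$. The free parts contribute $(n+1)^{1/2}$.

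By \eqref{Point}, $P_KF(u)$ is a sum of terms bounded by constant multiples of
\[
\mu*(wh)\le(\mu*w^2)^{1/2}(\mu*h^2)^{1/2},
\]
where $(w,h)=(|\nabla u_k|,|\nabla u_k|^{p-1})$ or $(w,h)=(W_k,W_k^{p-2}|u_k|)$. The first factor on the right obeys the same bounds \eqref{Sup} and \eqref{Weights} as $w$. The second has the same $L^2(\Omega\times\R^3)$ norm as $h$. We apply Proposition \ref{PropNull}(b) on each component and sum the squares. By \eqref{Weights} and \eqref{Rest}, the term of index $k$ contributes
\[
\lessapprox m_K\min(1,k/K)^{p-\delta}\,\eta_k^{\frac{p-3}2}k^{-\frac{5-p}2}m_k^{p-1}Z_k
\]
to $m_KZ_K$. In view of \eqref{Eps}, this proves \eqref{Rec}.

\subsection{Solving the recursion}
Let $\beta:=\frac{3p-5}2-2\delta$ and $\Theta:=N^{A\theta/2+C_1\delta}$, with $C_1$ large. Define
\[
B_K:=\begin{cases}1+\Theta K^{-\beta},&K\le1,\\1+\Theta K^{-p+2\delta},&K\ge1,\end{cases}\qquad Z_*:=\sup_KZ_K/B_K .
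\]
We have $Z_*<\infty$, because $Z_K\le(KT)^{1/2}\|\partial u_K\|_{L^\infty_tL^2_x}$ and $\partial u\in L^\infty_tH^1_x$. Note that $p-\delta-\frac{5-p}2-\beta=\delta>0$ and that $2\delta<c_1$. Summing geometric series therefore gives
\begin{equation}\label{Sum}
\sum_k\min(1,k/K)^{p-\delta}\varepsilon_kB_k\lesssim\begin{cases}\varepsilon_KB_K,&K\le1,\\K^{-\delta}B_K,&K\ge1.\end{cases}
\end{equation}
There are three cases.

\begin{itemize}
\item $K<1/T$. Then $Z_K\lesssim1$ by \eqref{Triv}.

\item $K>N^\delta$. We take $\Omega=J$ in \eqref{Rec}. By \eqref{Sum}, $Z_K\lesssim1+N^{-\delta^2/2}Z_*B_K$.

\item $1/T\le K\le N^\delta$. We take $\eta:=N^{-\delta}\min(1,K)^{\frac{5-p}{p-3}}$, so that
\[
\eta^{\frac{p-3}2}\max(1,\varepsilon_K)=N^{-\delta\frac{p-3}2}.
\]
The frequencies $k>N/2$ contribute $O(N^{-c_1}Z_*B_K)$ to the sum in \eqref{Rec}. By \eqref{Sum}, the last term of \eqref{Rec} is thus $O(N^{-c}Z_*B_K)$ for some $c>0$.

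Next, $\frac{5-p}{p-3}(2+\frac4\gamma)=\nu+1$ and $2\,\frac{5-p}{p-3}<\nu$. So Proposition \ref{PropCover} gives $n+1+Kn\ell\lesssim N^{C\delta}\max(1,K^{-\nu})$. Together with \eqref{Triv}, this shows that
\[
Z_K\lesssim\min\big((KT)^{1/2},\,N^{C\delta}\max(1,K^{-\nu/2})\big)+N^{-c}Z_*B_K .
\]
For $K\le1$ we have $\min(KT,K^{-\nu})\le T^{\theta'}K^{-2\beta}$, where $\theta':=\frac{(\nu-2\beta)_+}{\nu+1}\le\theta+4\delta$. If $C_1$ is large enough, the minimum in the last display is therefore $O(B_K)$, both for $K\le1$ and for $1\le K\le N^\delta$.
\end{itemize}

Altogether $Z_*\lesssim1+N^{-c}Z_*$, and hence $Z_*\lesssim1$. Since $A\theta<2p$ and $\delta$ is small, $\Theta\le N^{p-2\delta}$. So $B_K\lesssim1$ for $K\ge2^{-20}N$, and \eqref{Sum} gives the bound on $Y_K$. \qed

\section{Proof of ``Almost Morawetz estimate'' and ``Covering of the active times''}\label{SecMor}

Let $v=u_{\le N}$, $R=R_N$, $\g:=\operatorname{diag}(-1,1,1,1)$ and $r_p:=\frac{2(p+1)}{p-1}$. We define
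\[
\rho:=\Phi_N*v^2,\qquad G:=\tr(\g S)+r_pV,\qquad\TT^\circ:=S+V\g,\qquad\TT:=\TT^\circ-\tfrac12G\,\g .
\]
Thus $\TT$ is the stress-energy tensor of $v$, convolved with $\Phi_N$. Its energy density $e:=\TT^{00}$ satisfies $e\sim\tr S+V$ and $\int e\,dx\le2$, and it dominates all entries of $\TT$ and $\TT^\circ$. The equation for $v$ gives
\begin{equation}\label{Laws}
\sum_i\partial_i\TT^{ij}=-\Phi_N*(Ra^j),\qquad G=\tfrac12(\Delta-\partial_{tt})\rho+\Phi_N*(Rv).
\end{equation}
By \eqref{Boot}, the terms containing $R$ have norm at most $1$ in $L^1(J\times\R^3)$.

\subsection{Proof of Proposition \ref{PropMor}}

\emph{The weight.} There is a smooth function $d(t)\sim L_0+\min_i|t-t_i|$ with $|d^{(j)}|\lesssim_jd^{1-j}$. One can take the regularized distance \cite[Ch.~VI, \S2]{St} from $(t,L_0)$ to the set $\{(t_i,0)\}\subset\R^2$. We replace $L$ by the comparable function $L_0+c_0d$. Then $|L^{(j)}|\lesssim c_0L^{1-j}$ for $j\ge1$. From now on $L$ is evaluated at $\frac{t+t'}2$.

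Fix a smooth, convex, nondecreasing function $\varrho_0>0$ on $[0,\infty)$ that is constant near $0$ and equal to $r$ for $r\ge1$. It satisfies $0\le r\varrho_0'\le\varrho_0$. Put
\[
r:=|X-X'|,\quad \mathbf n:=\frac{X-X'}r,\quad\varrho:=L\varrho_0(r/L)\sim L+r,\quad\alpha:=\varrho^{\delta-2},\quad\mathbf m:=\alpha\,(X-X').
\]
Then $\partial_{X^i}\mathbf m_j=\mathbf H_{ij}+\delta_{i0}\,q_j$, where
\[
\mathbf H=\alpha\,\mathrm{Id}-\alpha_1\,\mathbf n\otimes\mathbf n,\qquad0\le\alpha_1:=-r\partial_r\alpha\le(2-\delta)\alpha .
\]
The vector $q$ comes from the variation of $L$. It vanishes for $r\ge L$ and satisfies $|q|\lesssim c_0L^{\delta-2}$. When $X$ and $X'$ are exchanged, $\mathbf H$ is even and $q$ is odd.

\smallskip
\emph{The identity.} Consider the vector field
\[
\mathcal X(X):=\int_{J\times\R^3}\big((\tr\TT')\,\mathrm{Id}-\TT'\big)\,\mathbf m\,dX' .
\]
Since $|\mathbf m|\lesssim(1+|t-t'|)^{\delta-1}$, we have $|\mathcal X|\lesssim T^\delta$. Integration by parts and \eqref{Laws} then give $\int_{J\times\R^3}\sum\TT^{ij}\partial_i\mathcal X_j\,dX=O(T^\delta)$. Symmetrizing in $X$ and $X'$, we obtain
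\begin{equation}\label{Ident}
\iint\mathcal B(\TT,\TT')+\mathcal B_1(\TT,\TT')\,dX\,dX'=O(T^\delta),
\end{equation}
where
\begin{align*}
\mathcal B(\mathsf A,\mathsf B)&:=\tr(\mathbf H\mathsf A)\tr\mathsf B+\tr(\mathbf H\mathsf B)\tr\mathsf A-2\tr(\mathbf H\mathsf{AB}),\\
\mathcal B_1(\mathsf A,\mathsf B)&:=\sum_jq_j\big(\mathsf A\tr\mathsf B-\mathsf B\tr\mathsf A-\mathsf{AB}+\mathsf{BA}\big)^{0j}.
\end{align*}
Let $\pi:=\mathrm{Id}-\mathbf n\otimes\mathbf n$ and $\langle\mathsf A,\mathsf B\rangle_\pi:=\langle\pi\mathsf A\pi,\pi\mathsf B\pi\rangle$. Expanding, one finds
\[
\mathcal B=(2\alpha-\alpha_1)\langle\cdot,\cdot\rangle+\alpha_1\langle\cdot,\cdot\rangle_\pi,\qquad2\alpha-\alpha_1\ge\delta\alpha .
\]

\smallskip
\emph{Positivity.} The inequalities of this step are linear in $(S,V)$ and in $(S',V')$. So it suffices to check them for $S=a\otimes a$ and $S'=a'\otimes a'$. Write $a=(a_0,a_x)$ and $Q:=|a_x|^2-a_0^2$, so that $G=Q+r_pV$.

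We have $\langle S,\g\rangle=3a_0^2+|a_x|^2$ and $\langle\g,\g\rangle=0$. Hence
\begin{equation}\label{Pos1}
\langle\TT^\circ,\TT^{\circ\prime}\rangle+\tfrac12(V'G+VG')\ge\Gamma .
\end{equation}

For the second form, rotate the space variables so that $\mathbf n=(n_0,n_1,0,0)$, and put $\lambda:=n_0^2-n_1^2\in[-1,1]$. On $\mathbf n^\perp$ the matrix $\pi\g\pi$ has the eigenvalues $\lambda,1,1$, and the first eigenvector is $(n_1,-n_0,0,0)$. Therefore $\langle\g,\g\rangle_\pi=2+4\lambda$, and
\begin{align*}
\langle S,\g\rangle_\pi&=2(n_1a_0-n_0a_1)^2+(1+\lambda)(a_2^2+a_3^2)\ge0,\\
\langle S,\g\rangle_\pi-2\lambda Q&=2(n_0a_0-n_1a_1)^2+(1-\lambda)(a_2^2+a_3^2)\ge0 .
\end{align*}
As $r_p>1$, a convex combination of these gives $\langle S,\g\rangle_\pi-\frac{2\lambda}{r_p}Q\ge0$. Also $\langle S,S'\rangle_\pi=|\pi a\wedge\pi a'|^2\ge0$. It follows that
\begin{equation}\label{Pos2}
\langle\TT^\circ,\TT^{\circ\prime}\rangle_\pi-\tfrac{2\lambda}{r_p}(V'G+VG')\ge(2+4\lambda-4\lambda)VV'\ge0 .
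\end{equation}
Let $\alpha_2:=\frac12(2\alpha-\alpha_1)-\frac{2\lambda}{r_p}\alpha_1$. By \eqref{Pos1} and \eqref{Pos2},
\begin{equation}\label{Pos}
\mathcal B(\TT^\circ,\TT^{\circ\prime})+\alpha_2(V'G+VG')\ge\delta\alpha\Gamma .
\end{equation}

The expression $\mathcal B_1(a\otimes a,a'\otimes a')$ is quadratic in $a$ and in $a'$, and it vanishes when they are parallel. So it is $O(|q||a\wedge a'||a||a'|)$. The terms of $\mathcal B_1(\TT^\circ,\TT^{\circ\prime})$ that contain $V$ or $V'$ are $O(|q|\Gamma)$. As $c_0$ is small, Young's inequality gives
\begin{equation}\label{Var}
|\mathcal B_1(\TT^\circ,\TT^{\circ\prime})|\le\tfrac\delta4\alpha\Gamma+Cc_0^2L^{\delta-2}\mathbf 1_{|t-t'|\le L}\,ee' .
\end{equation}
The integral of the last term is
\[
\lesssim c_0^2\int_JL^{\delta-1}dt\lesssim nc_0^2\int_0^T(L_0+c_0t)^{\delta-1}dt\lesssim nc_0T^\delta .
\]

\smallskip
\emph{The terms containing $G$.} In \eqref{Ident} we replace $\TT$ by $\TT^\circ$, and then $\TT'$ by $\TT^{\circ\prime}$. We also add the term with $\alpha_2$ that appears in \eqref{Pos}. Up to exchanging $X$ and $X'$, the resulting errors are finitely many integrals of the form
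\[
\iint G(X)\,\mathcal K(X,X')\,e_*(X')\,dX\,dX',\qquad|e_*|\lesssim e,\qquad|\partial_X^j\mathcal K|\lesssim\varrho^{\delta-2-j}\quad(j\le2).
\]
The bounds on $\mathcal K$ hold because $\mathbf H$, $q$ and $\alpha_2$ do not depend on $L$ for $r\ge L$, and are smooth at scale $L$ for $r\le L$.

We substitute the formula \eqref{Laws} for $G$. The term $\Phi_N*(Rv)$ contributes $O(1)$. In the other term we integrate by parts twice. At the endpoints of $J$, Hardy's inequality gives
\[
\int\big(|\partial_t\rho|\varrho^{\delta-2}+\rho\,\varrho^{\delta-3}\big)dx\lesssim(1+|t-t'|)^{\delta-1},
\]
so the boundary terms are $O(T^\delta)$. There remains $O(\iint\varrho^{\delta-4}\rho\,e')$.

Since $r_p=3+\gamma$, Young's inequality gives $\varrho^{-2}\rho\le\epsilon V+C_\epsilon\varrho^{-3-\gamma}$ for any $\epsilon>0$. We have $Ve'\lesssim\Gamma$. So for small $\epsilon$ the terms with $\epsilon V$ total at most $\frac\delta4\iint\alpha\Gamma$. For the last term we integrate first in $x$, then in $x'$, then in $t-t'$:
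\[
\iint\varrho^{\delta-5-\gamma}e'\,dX\,dX'\lesssim\int_JL^{\delta-1-\gamma}dt\lesssim nc_0^{-1}L_0^{\delta-\gamma}\le nc_0^{-1}L_0^{-\gamma}T^\delta .
\]
Combining these bounds with \eqref{Ident}, \eqref{Pos} and \eqref{Var} proves the proposition. \qed

\subsection{Proof of Proposition \ref{PropCover}}
Set
\[
\zeta:=N^{-\delta}\eta,\qquad c_0:=N^{-\delta}T^{-\delta}\zeta^2,\qquad L_0:=c_0^{-2/\gamma}\le N^{C\delta}\eta^{-4/\gamma}.
\]
If $L_0>T$ there is nothing to prove. Otherwise it suffices to show that any family $t_1,\dots,t_n$ of active times, at mutual distances greater than $L_0$, has $n\lesssim T^\delta\zeta^{-2}$.

We discard the last time, so that the windows $I_i:=[t_i,t_i+L_0]$ are disjoint and contained in $J$. We also discard the $O(1/\zeta)$ windows on which $\|\Phi_N*(Ra)\|_{L^1(I_i\times\R^3)}>\zeta/16$. By H\"older's inequality, on every ball $B$ of radius $O(L_0)$,
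\begin{equation}\label{Holder}
L_0^{-2}\int_B(v^2+\rho)\,dx\lesssim L_0^{-\frac{5-p}{p+1}}\le\zeta^2 .
\end{equation}

\begin{itemize}
\item \emph{Concentration at time $t_i$.} There are $k\le N/2$ and $x_i$ such that $|P_kv(t_i,x_i)|>(\eta k)^{1/2}$. Bernstein's inequality gives $\|P_kv\|_{L^\infty}\lesssim k^{3/(p+1)}$. Hence $k\gtrsim\eta^{\frac{p+1}{5-p}}$, and so $kL_0\gtrsim\eta^{-2}$.

Let $\tilde v$ be $v(t_i)$ multiplied by a cutoff adapted to $B(x_i,L_0)$ and equal to $1$ on $B(x_i,L_0/2)$. Since $\|v\|_{L^6}\lesssim1$,
\[
|P_k(v(t_i)-\tilde v)(x_i)|\lesssim(kL_0)^{-1}k^{1/2}\lesssim\eta^2k^{1/2}.
\]
Given $\omega\in S^2$, we apply Cauchy--Schwarz on the Fourier side, separately for $|\xi\wedge\omega|\le\eta^2k$ and for $|\xi\wedge\omega|>\eta^2k$. This gives
\[
|P_k\tilde v(x_i)|\lesssim\eta^2k^{1/2}\|\nabla\tilde v\|_{L^2}+\big(k\log\tfrac1\eta\big)^{1/2}\|\nabla_{\omega^\perp}\tilde v\|_{L^2}.
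\]
Now $\log\frac1\eta\lesssim\log N$, and \eqref{Holder} controls the derivative of the cutoff. We conclude that
\[
\int_{B(x_i,L_0)}|\nabla_{\omega^\perp}v(t_i)|^2dx\ge\zeta\qquad\text{for all }\omega\in S^2 .
\]

\item \emph{Persistence.} Consider the current $\mathcal J^l:=\TT^{l0}-\sum_{j\ge1}\omega_j\TT^{lj}$. Before convolution with $\Phi_N$, put
\[
y_1:=\tfrac12|(\partial_t+\omega\cdot\nabla)v|^2,\qquad y_2:=\tfrac12|\nabla_{\omega^\perp}v|^2,\qquad y_3:=\tfrac{|v|^{p+1}}{p+1}.
\]
The time component of the current is $y_1+y_2+y_3$. Its spatial part has squared length $(y_2+y_3-y_1)^2+4y_1y_2\le(y_1+y_2+y_3)^2$. So the flux of $\mathcal J$ into a forward light cone is nonnegative. Since $\Phi_N$ has at least half of its mass in the unit ball, $\int_{B(x_i,2L_0)}\mathcal J^0(t_i)\,dx\ge\zeta/4$. By \eqref{Laws},
\begin{equation}\label{Persist}
\int_{B(x_i,3L_0)}\mathcal J^0(t)\,dx\ge\zeta/8\qquad\text{for all }t\in I_i,\ \omega\in S^2 .
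\end{equation}

\item \emph{Lower bound for $\Gamma$.} Let $0\le\chi\le1$ be a spacetime cutoff adapted to $I_i\times B(x_i,4L_0)$, and equal to $1$ on the middle third of $I_i$ times $B(x_i,3L_0)$. A bar denotes integration against $\chi$. By \eqref{Laws} and \eqref{Holder}, $|\bar G|\lesssim L_0\zeta^2+1\lesssim L_0\zeta^2$.

Let $s_1\ge s_2$ be the two largest eigenvalues of the nonnegative matrix $\bar S$. Then $\bar S=\hat a\otimes\hat a+O(s_2)$ for some vector $\hat a$. Choose $\omega$ parallel to $\hat a_x$, with $\hat a_0\,\omega\cdot\hat a_x\ge0$. Then
\[
\overline{\mathcal J^0}=\tfrac12(|\hat a_0|-|\hat a_x|)^2+O(s_2+\bar V).
\]
Moreover
\[
(|\hat a_0|-|\hat a_x|)^2\le\big||\hat a_x|^2-\hat a_0^2\big|\lesssim|\bar G|+\bar V+s_2 .
\]
By \eqref{Persist}, $\overline{\mathcal J^0}\gtrsim L_0\zeta$. As $\zeta$ is small, it follows that $s_2+\bar V\gtrsim L_0\zeta$. Hence
\[
\iint\chi\chi'\,\Gamma=\langle\bar S,\bar S\rangle+2\bar V\tr\bar S+\bar V^2\ge(s_2+\bar V)^2\gtrsim L_0^2\zeta^2 .
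\]
\end{itemize}

We now apply Proposition \ref{PropMor} to the $n'$ times that were not discarded, if there are any. On the support of $\chi\chi'$ its weight is $\gtrsim L_0^{-2}$, and these supports are disjoint. Since $c_0^{-1}L_0^{-\gamma}=c_0$, we get
\[
n'\zeta^2\lesssim T^\delta+n'c_0T^\delta=T^\delta+N^{-\delta}n'\zeta^2 .
\]
Thus $n'\lesssim T^\delta\zeta^{-2}$, and the same bound holds for $n$. \qed

\section{Proof of ``Almost conservation law''}

All norms and integrals are over $J\times\R^3$. By Proposition \ref{PropLong}, $Z_K\lesssim1$ and $Y_K\lesssim K^{-\delta}$ for $K\ge2^{-20}N$. We first note that for dyadic $j\ge2^{-10}N$ and every $k$,
\begin{equation}\label{Bil2}
\big\|(\tau W_k)\big(j|u_j|+|\partial u_j|\big)\big\|_{L^2}\lessapprox m_j^2 .
\end{equation}
Indeed $W_k\le W_j+\sum_{j<k'\le k}|u_{k'}|$. The term $W_j$ is covered by \eqref{Bil}. The term $u_{k'}$ is covered by \eqref{Bil} with the roles of the two factors exchanged. This gives $jm_jm_{k'}/k'$, which is summable in $k'$.

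Let $H\ge N$, $v:=u_{\le H}$ and $b:=u_{\le H/64}$. The support of $\hat\Phi_H$ allows us to drop $P_{\le H}$ from $R_H$ when it multiplies $b$. Hence
\[
\Phi_H*(R_H\mathcal Dv)=X_1-X_2-X_3,
\]
where
\begin{align*}
X_1&:=\sum_{H/64<j\le H}\Phi_H*(R_H\,\mathcal Du_j),\qquad X_2:=\sum_{k>H}\Phi_H*\big(u_kF'(b)\,\mathcal Db\big),\\
X_3&:=\sum_{k>H}\Phi_H*\Big(\big(F(u_{\le k})-F(u_{\le k/2})-F'(b)u_k\big)\mathcal Db\Big).
\end{align*}

\begin{itemize}
\item \emph{Estimate of $X_1$.} By the support of $\hat\Phi_H$ again, $R_H$ may be replaced by $\sum_{H/128\le K\le4H}P_KR_H$. Each $P_KR_H$ satisfies the pointwise bound \eqref{Point}. By \eqref{Bil}, \eqref{Bil2} and \eqref{Rest},
\begin{align*}
\iint|\mathcal Du_j|\,\tau|\nabla u_k|^p&\lessapprox m_H^2\,k^p\,k^{-\frac{5-p}2}m_k^{p-1}Z_k\qquad(k\le K/32),\\
\iint|\mathcal Du_j|\,\tau\big(W_k^{p-1}|u_k|\big)&\lessapprox m_H^2\,k^{-\frac{5-p}2}m_k^{p-1}Z_k .
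\end{align*}
Summing with \eqref{Eps}, we get $\|X_1\|_{L^1}\lessapprox m_H^2\sum_{K\sim H}Y_K\lesssim m_H^2H^{-\delta}$.

\item \emph{Estimate of $X_2$.} In the term of index $k$ we may apply to $F'(b)\mathcal Db$ a smooth projection $\tilde P_k$, with symbol equal to $1$ for $k/4\le|\xi|\le4k$ and supported in $k/8\le|\xi|\le8k$. It annihilates $1,b,\dots,b^4$, and also $b^i\partial b$ for $i\le3$.

For the first component of $\mathcal Db$ we use $bF'(b)=pF(b)$ and argue as in \eqref{Taylor}. For the other components we expand $F'$ to order $d-1$, with remainder $O(|b(x-y)-b(x)|^{p-1})$, and use Young's inequality. In both cases
\[
|\tilde P_k(F'(b)\mathcal Db)|\lesssim k^{1-p}\,\mu*|\partial b|^p\lesssim k^{1-p}\sum_{k'\le H}(H/k')^\delta\,\mu*|\partial u_{k'}|^p .
\]
By \eqref{Bil} and \eqref{Rest},
\[
\iint|u_k|\,\tau|\partial u_{k'}|^p\lessapprox k^{-1}m_km_H\,(k')^p\,\varepsilon_{k'}Z_{k'} .
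\]
So the term of index $k$ is $\lessapprox(H/k)^pm_km_HY_H$. Summing over $k>H$ gives $\|X_2\|_{L^1}\lessapprox m_H^2H^{-\delta}$.

\item \emph{Estimate of $X_3$.} We have
\[
|F(u_{\le k})-F(u_{\le k/2})-F'(b)u_k|\lesssim|u_k|\,W_k^{p-2}\sum_{H/64<j\le k}|u_j| .
\]
By \eqref{Bil}, \eqref{Sup} and \eqref{Bil2}, the contribution of the pair $(j,k)$ is at most a constant times
\[
\|u_k\mathcal Db\|_{L^2}\|W_k\|_{L^\infty}^{p-3}\|W_ku_j\|_{L^2}\lessapprox\frac{Hm_Hm_k}k\,(k^{1/2}m_k)^{p-3}\,\frac{m_j^2}j .
\]
Since $2(1-s)<1$, we have $\sum_{j>H/64}m_j^2/j\lesssim m_H^2/H$. Using $m_H\le m_k$ and \eqref{Eps}, we find $\|X_3\|_{L^1}\lessapprox m_H^2\sum_{k>H}\varepsilon_k\lesssim m_H^2H^{-\delta}$.
\end{itemize}

The remaining logarithms are powers of $\log H$, which are absorbed by $H^{-\delta/2}$. \qed

\section{Null plane estimates for the wave equation}\label{SecNull}

\subsection{Proof of Proposition \ref{PropNull}(a)}
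Let $z=e^{-it|D|}f$ be as in the definition of $[\cdot]_K$. In polar coordinates,
\[
z(t,x)=\int_{S^2}z_\omega(x\cdot\omega-t)\,d\omega,\qquad z_\omega(\sigma):=(2\pi)^{-3}\int_0^\infty e^{ir\sigma}\hat f(r\omega)r^2\,dr .
\]
For $\mathcal C\subset S^2$, let $f_{\mathcal C}$ and $z_{\mathcal C}$ be the parts of $f$ and $z$ with directions in $\mathcal C$. For any family of functions $h_\omega$, the Minkowski, Cauchy--Schwarz and Plancherel inequalities give
\begin{equation}\label{Plane}
\Big\|\int_{\mathcal C}z_\omega h_\omega\,d\omega\Big\|_{L^2(J\times\R^3)}\lesssim K\operatorname{diam}(\mathcal C)\,\|f_{\mathcal C}\|_{L^2}\sup_{\omega\in\mathcal C,\,\sigma}\|h_\omega\|_{L^2(\Pi_{\omega,\sigma})}.
\end{equation}

\emph{Estimate of $[g]_K$.} By a finite decomposition, we may assume that the directions of $f$ lie in one curvilinear square $\mathcal C_0$ of diameter at most $2^{-j_0}$, where $j_0:=30$. Let $\omega_0$ be its centre.

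Take a smooth function $\chi$ with $\chi(y)+\chi(-y)=1$ and $\chi(y)=0$ for $y\le-\frac1{10}$. Put $g_+:=\chi(\omega_0\cdot D/k)g$. As $g$ is real, $g=g_++\overline{g_+}$, so $|zg|\le2|zg_+|$.

Subdivide $\mathcal C_0$ dyadically, so that the squares $\mathcal C$ of level $j\ge j_0$ have diameter at most $2^{-j}$ and centres $\omega_{\mathcal C}$. Set
\[
\kappa_j:=100\cdot2^{-j}\max(k,K),\qquad\psi_{\mathcal C}(\xi):=\phi\big((\xi\wedge\omega_{\mathcal C})/\kappa_j\big).
\]
Let $Q_{\mathcal C_0}:=1-\psi_{\mathcal C_0}$. For the other squares let $Q_{\mathcal C}:=\psi_{\mathcal C'}-\psi_{\mathcal C}$, where $\mathcal C'$ is the parent of $\mathcal C$. Let $j_1>j_0$ be the first level with $\kappa_{j_1}\le T^{-1}\min(1,K/k)^2$. Then $j_1\lesssim\log(2+T(k+K))$, and telescoping gives
\[
zg_+=\sum_{j=j_0}^{j_1}\ \sum_{\mathcal C\text{ of level }j}z_{\mathcal C}\,Q_{\mathcal C}(D)g_++\sum_{\mathcal C\text{ of level }j_1}z_{\mathcal C}\,\psi_{\mathcal C}(D)g_+ .
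\]

Suppose that $\xi\in\operatorname{supp}Q_{\mathcal C}$ and $|\xi|\le4k$. Then $|\xi\wedge\omega|\sim\kappa_j$ for every $\omega\in\mathcal C$. So $Q_{\mathcal C}(D)g_+$ is obtained from $\nabla_{\omega^\perp}g$ by a multiplier of size $\kappa_j^{-1}$, adapted to a box of dimensions $k\times\kappa_j\times\kappa_j$ along $\omega_{\mathcal C}$. Its kernel has $L^1$ norm $O(\kappa_j^{-1})$. A spatial translation only changes $\sigma$, and therefore $\|Q_{\mathcal C}(D)g_+\|_{L^2(\Pi_{\omega,\sigma})}\lesssim\kappa_j^{-1}$. By \eqref{Plane},
\[
\|z_{\mathcal C}\,Q_{\mathcal C}(D)g_+\|_{L^2}\lesssim K2^{-j}\kappa_j^{-1}\|f_{\mathcal C}\|_{L^2}\lesssim\min(1,K/k)\|f_{\mathcal C}\|_{L^2}.
\]
At the last level, Cauchy--Schwarz on the Fourier side gives $\|\psi_{\mathcal C}(D)g_+\|_{L^\infty}\lesssim\kappa_{j_1}^{1/2}\|\nabla g\|_{L^\infty_tL^2_x}$. So $z_{\mathcal C}\,\psi_{\mathcal C}(D)g_+$ obeys the same bound.

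It remains to sum the squares of a given level $j>j_0$. Any spatial frequency $\xi$ of one of these products satisfies $|\xi\wedge\omega_{\mathcal C}|\lesssim\kappa_j$. It also satisfies $\xi\cdot\omega_{\mathcal C}\gtrsim\max(k,K)$. This is clear if $k\le K/100$. If $k>K/100$, then $\kappa_j\ll k$, and the cutoff $\chi$ forces the frequency of the second factor to be nearly parallel to $+\omega_{\mathcal C}$.

Hence the direction of $\xi$ is within $O(2^{-j})$ of $\omega_{\mathcal C}$, and the products of a given level are almost orthogonal. Summing over the levels gives $[g]_K\lesssim\min(1,K/k)\log(2+T(k+K))$.

\smallskip
\emph{Estimate of $[\partial g]_K$.} The functions $\partial_{x_i}g/k$ satisfy the hypotheses on $g$, up to a constant. This gives the bound for $\nabla g$. For the time derivative we write
\[
z\,\partial_tg=\int_{S^2}z_\omega\,(\partial_t+\omega\cdot\nabla)g\,d\omega-\sum_{i=1}^3\Big(\int_{S^2}z_\omega\,\omega_i\,d\omega\Big)\partial_{x_i}g .
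\]
The integrals in parentheses are free waves, so the last sum has already been estimated. In the first term we cut $S^2$ into squares of diameter $\sim\min(1,k/K)$. The pieces are almost orthogonal, and \eqref{Plane} bounds each of them by $C\min(k,K)\|f_{\mathcal C}\|_{L^2}$. \qed

\subsection{Proof of Proposition \ref{PropNull}(b)}
Bisect $I$ repeatedly, until the intervals have length at most $1/M$. This takes $O(\log(2+MT))$ generations. The region $\{t'<t\}$ is the union of small triangles along the diagonal and of squares $\{t'\in I_-,\ t\in I_+\}$, where $I_\pm$ are the two halves of a bisected interval.

On a square, the operator is the adjoint of $f\mapsto\overline{w_2}\,e^{-it'|D|}f$, followed by $\mathfrak m(D)$ and by $f\mapsto w_1e^{-it|D|}f$. All three act on frequencies in the annulus, so the norm is at most $1$. On a triangle, the norm is at most $M$ times the length of the interval, hence at most $1$. The squares of one generation have disjoint projections on both axes, and so do the triangles. Summing over the generations completes the proof. \qed

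\end{document}
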